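\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{remark}{Remark}
\newcommand{\dX}{\mathbb X}
\newcommand{\dR}{\mathbb R}
\newcommand{\dE}{\mathbb E}
\newcommand{\EE}{\mathbf E}
\newcommand{\LL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tv}{{\textsc{tv}}}
\newcommand{\tls}{{\rm t}_{\textsc{ls}}}
\newcommand{\tmls}{{\rm t}_{\textsc{mls}}}
\newcommand{\tat}{{\rm t}_{\textsc{at}}}

\title{Dimension-free log-Sobolev inequalities\\ from path coupling}
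\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\emph{Path coupling}, also known as positive Ollivier curvature, is a standard way to prove that a
high-dimensional Markov chain mixes fast. Peres and Tetali, and then Salez and Youssef, conjectured
that it also implies a log-Sobolev inequality. M\"unch disproved both conjectures, and the known
positive results need restrictive assumptions such as non-negative sectional curvature or bounded
degree. We show that the missing parameter is the rate at which a coupling pushes neighbors apart,
which in typical applications has the same order as the curvature. This gives a sharp and
dimension-free log-Sobolev inequality for all positively curved reversible chains. For marginally
stable spin systems, we prove that path coupling implies approximate tensorization of entropy, with a
constant that is independent of the volume, the interaction graph and the alphabet. We then extend the
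optimal mixing theorem of Chen, Liu and Vigoda to multi-spin systems of unbounded degree, under
coupling independence. In particular, Glauber dynamics for $q$-colorings mixes in $O(n\log n)$ steps
whenever $q\ge(11/6+\delta)\Delta$, uniformly in the maximum degree $\Delta$.
\end{abstract}

\section{Introduction}

Log-Sobolev inequalities yield hypercontractivity, entropy decay and concentration of measure
\cite{DS,BT}. They are usually hard to prove, whereas a contractive coupling can often be found by a
short local computation \cite{BD}. Our purpose is to turn such couplings into log-Sobolev
inequalities. Consider an irreducible Markov chain on a finite set $\dX$, whose jump rates $T(x,y)$
are reversible with respect to a probability measure $\pi$. Write $\EE$ for expectation under $\pi$,
and set
\[
(\LL f)(x):=\sum_{y}T(x,y)\big(f(y)-f(x)\big),\qquad P_t:=e^{t\LL},\qquad \cE(f,g):=-\EE[f\LL g].
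\]
Let $\cE(f):=\cE(f,f)$ and $\Ent(f):=\EE[f\log f]-\EE[f]\log\EE[f]$. The constants $\tls$ and $\tmls$
are the optimal ones in the log-Sobolev inequality (LSI) and its modified version (MLSI),
\[
\Ent(f)\le\tls\,\cE(\sqrt f),\qquad \Ent(f)\le\tmls\,\cE(f,\log f)\qquad (f>0).
\]
Let $\dist$ be the graph distance defined by the allowed jumps, and $\Lip$ the associated Lipschitz
constant. A \emph{coupling} at a pair of neighbors $(x,y)$ is a family of rates $c(x',y')\ge0$ such
that $\sum_{y'}c(x',y')=T(x,x')$ for $x'\ne x$ and $\sum_{x'}c(x',y')=T(y,y')$ for $y'\ne y$. The
\emph{Ollivier curvature} is at least $\kappa$ if every pair of neighbors has a coupling with
\begin{equation}\label{ricci}
\sum_{x',y'}c(x',y')\big(\dist(x',y')-1\big)\le-\kappa .
\end{equation}
This path coupling condition is equivalent to the contraction $\Lip(P_tf)\le e^{-\kappa t}\Lip(f)$
\cite{Oll,MW}. We assume throughout that $\kappa>0$.

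Peres and Tetali conjectured that \eqref{ricci} implies $\tmls\le C/\kappa$ (see \cite{ELL}). M\"unch
\cite{M23} found a counterexample. Salez and Youssef \cite{SY} then proposed the weaker bound
$\tls\le C\log d/\kappa$, where $T$ is a transition matrix and $1/d$ is its smallest non-zero entry.
They proved the analogous statement for Bakry-\'Emery curvature, by showing that log-Sobolev
extremizers satisfy $\Lip(\log f)\le14\log d$. M\"unch \cite{M25} disproved their conjecture too. Both
predictions do hold under \emph{non-negative sectional curvature}, that is, when some coupling never
increases the distance \cite{M23,CMS,SY}. Most path coupling arguments, however, do create new
disagreements, and only control their number on average.

We replace this assumption by a quantitative one. Say that the chain is \emph{$(\kappa,R)$-curved} if
\eqref{ricci} holds and every pair of neighbors has a possibly different coupling with
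\begin{equation}\label{sectional}
\sum_{x',y'}c(x',y')\big(\dist(x',y')-1\big)_+\le R .
\end{equation}
Non-negative sectional curvature is the case $R=0$. We also replace $d$ by the \emph{access rate}
\[
b:=\min_{x\ne y}\ \frac1{\dist(x,y)}\sum_{z:\ \dist(z,y)<\dist(x,y)}T(x,z).
\]

\begin{theorem}[Curvature and LSI]\label{th:general}
Every $(\kappa,R)$-curved chain satisfies
\[
\tls\le\frac{27}{\kappa}+\frac{36(\kappa+R)}{\kappa^2}\log\Big(1+\frac{4\kappa}{b}\Big).
\]
Conversely, for all $\kappa,R,b>0$, there is a $(\kappa,R)$-curved chain with access rate at least $b$
such that $\tls\ge\frac{R}{10\kappa^2}\log(1+\frac{\kappa}{6b})$.
\end{theorem}

The two bounds agree up to a universal factor whenever $R\ge\max(\kappa,b)$.

\begin{remark}[The Salez-Youssef conjecture]\label{rk:SY}
If $T$ is a transition matrix, the diameter is at most $2/\kappa$ \cite{Oll}, so that
$b\ge\kappa/(2d)$. Hence $\tls\le C(1+R/\kappa)\log(2d)/\kappa$, and the conjecture of \cite{SY} is
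true for every family of chains with $R=O(\kappa)$.
\end{remark}

\begin{remark}[Dimension]
The parameters $\kappa$, $R$ and $b$ do not deteriorate when independent chains are run in parallel.
Theorem \ref{th:general} is therefore dimension-free. By contrast, $d\ge n$ for a random-scan dynamics
on $n$ sites.
\end{remark}

The main motivation for these conjectures comes from spin systems, where we can say more. Let $\mu$ be
a probability measure on $\Omega=Q^V$, with $Q$ finite and $|V|=n$. It plays the role of $\pi$, and
need not have full support. Let $\mu_S^x$ be its conditional law given that the spins outside
$S\subseteq V$ agree with $x$, and let $\mu_j(\cdot|x)$ be the law of the spin at $j$ under
$\mu_{\{j\}}^x$. Write $\Ent_Sf(x)$ for the entropy of $f$ under $\mu_S^x$. The \emph{approximate
tensorization} constant $\tat$ is the optimal one in
\[
\Ent(f)\le\tat\sum_{j\in V}\EE[\Ent_jf].
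\]
The \emph{Gibbs sampler}, or Glauber dynamics, resamples each spin $j$ from $\mu_j(\cdot|x)$ at rate
one. It satisfies $\tmls\le\tat$, and its discrete-time version mixes in
$O(\tat\,n\log\log(1/\mu_{\min}))$ steps, where $\mu_{\min}$ is the smallest non-zero value of $\mu$
\cite{CMT,CLV}. The \emph{stability constant} $B$ is the smallest number such that
\begin{equation}\label{stability}
\mu_j(a|x)\le B\,\mu_S^x(X_j=a)\qquad\text{for all }x\in\mathrm{supp}\,\mu,\ j\in S\subseteq V,\ a\in Q.
\end{equation}
This is a form of the marginal stability of \cite{CFYZ,CE}. Unlike the usual lower bounds on
marginals, it allows individual spin values to be very unlikely.

Call a generator $\LL$ on $\Omega$ \emph{$s$-local} if each jump modifies at most $s$ spins, and each
spin is modified at rate at most one. Let $\LL_S$ be obtained by suppressing the jumps that modify a
spin outside $S$. It acts on the \emph{faces} $\{y: y=x\text{ outside }S\}$, with
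$x\in\mathrm{supp}\,\mu$.

\begin{theorem}[Path coupling and entropy factorization]\label{th:spin}
Let $\LL$ be $s$-local and reversible with respect to $\mu$. Suppose that every $\LL_S$ is
$(\kappa,R)$-curved on each of its faces for the Hamming distance, with $\kappa\le1$. Then, for all
$f\ge0$,
\[
\Ent(f)\le\sum_{j\in V}\EE[\Ent_jf]+\frac{2304\,s(1+R)\log(eB)}{\kappa^2}\,\cE(\sqrt f).
\]
\end{theorem}

Nothing is assumed about the range or the form of the interactions. For the Gibbs sampler, the
hypothesis reduces to the plain path coupling condition
\begin{equation}\label{dobrushin}
\sum_{j\in V}\big\|\mu_j(\cdot|x)-\mu_j(\cdot|y)\big\|_\tv\le1-\kappa
\qquad\text{for all }x,y\in\Omega\text{ that differ at one site}.
\end{equation}
Here $\mu_j(\cdot|x)$ may be any law not depending on $x_j$ when the conditioning has probability
zero. If $\mu$ has full support, the best $\kappa$ in \eqref{dobrushin} is exactly the Ollivier
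curvature.

\begin{corollary}[Gibbs samplers]\label{co:gibbs}
Under \eqref{dobrushin}, we have $\tmls\le\tat\le C\log(eB)/\kappa^2$ with $C$ universal. If moreover
$\mu_j(a|x)\ge\mu_\star>0$ for all $j,a,x$, then
\[
\tls\le\frac{27}\kappa+\frac{36}{\kappa^2}\log\Big(1+\frac{4\kappa}{\mu_\star}\Big)
\le\frac{171}{\mu_\star\kappa}.
\]
\end{corollary}

Thus the Peres-Tetali conjecture holds for all Gibbs samplers with $\mu_\star$ bounded below, even for
the unmodified LSI. The closest earlier results are of two kinds. Marton \cite{Mar} proved approximate
tensorization when the worst-case influence matrix has $\ell^2$ norm less than one, with a constant
proportional to $1/\mu_\star$; see \cite{CMT,CMS} for other weak dependence conditions. Blanca et al.\
\cite{BCC} and Liu \cite{Liu} deduced it from contractive couplings of local dynamics, with a constant
that depends on the maximum degree and on a lower bound on the marginals.

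\begin{remark}[Sharpness]
The factor $\log(eB)$ in the bound on $\tat$ is necessary. On $\{0,1\}^2$, give weight $1$ to $(0,0)$
and weight $\varepsilon<1$ to the other states. Then \eqref{dobrushin} holds with $\kappa=1/2$ and
$B\le2/\varepsilon$, while $f={\bf 1}_{(1,1)}$ gives $\tat\ge\log(1/\varepsilon)/(2\log2)$.
\end{remark}

Because Theorem \ref{th:spin} tolerates arbitrary interactions, it can be applied to marginals of a
Gibbs measure. This lets us reach systems for which no contractive local dynamics is known. Let $G$ be
a graph on $V$ with degrees at most $\Delta$, and let
$\mu(x)\propto\prod_jw_j(x_j)\prod_{i\sim j}w_{ij}(x_i,x_j)$ with non-negative weights. We define
$\mu_S^x$ for \emph{every} $x\in\Omega$ by keeping only the factors that involve a vertex of $S$, and
we assume that this can always be normalized. Let $W_1$ be the Wasserstein distance for the Hamming
metric on $\Omega$.

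\begin{theorem}[Optimal mixing at unbounded degree]\label{th:CI}
For all $A,B,K\ge1$, there are $\Delta_0,C<\infty$ with the following property. Suppose that
$\Delta\ge\Delta_0$, that \eqref{stability} holds, and that
\begin{equation}\label{CI}
\big\|\mu_j(\cdot|x)-\mu_j(\cdot|y)\big\|_\tv\le\frac A\Delta,\qquad W_1(\mu_S^x,\mu_S^y)\le K,
\end{equation}
for all $j\in V$, all $S\subseteq V$, and all $x,y$ that differ at one site. Then $\tat\le C$.
\end{theorem}

The first condition in \eqref{CI} makes the sum in \eqref{dobrushin} bounded, rather than less than
one. The second is known as \emph{coupling independence}, and implies spectral independence. For bounded
degrees and marginals, Chen, Liu and Vigoda \cite{CLV} proved that spectral independence implies
$\tat=O(1)$. The degree restriction was later removed for classes of two-spin systems
\cite{AJKPV,CFYZ,CE}. For multi-spin systems of unbounded degree, Chen and Feng \cite{CF} used coupling
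independence to obtain the optimal spectral gap, which by itself only bounds the mixing time by a
quantity quadratic in $n$. Theorem \ref{th:CI} is the entropic counterpart of their result. Here is its
main application, in which $\alpha_\star\approx1.763$ solves $\alpha=e^{1/\alpha}$.

\begin{corollary}[Colorings]\label{co:colorings}
Fix $\delta>0$, and let $G$ have $n$ vertices and maximum degree $\Delta\ge3$. Suppose that
$q\ge(11/6+\delta)\Delta$, or that $G$ is triangle-free and $q\ge(\alpha_\star+\delta)\Delta$. Then the
uniform measure on proper $q$-colorings satisfies $\tat=O_\delta(1)$, and Glauber dynamics mixes in
$O_\delta(n\log n)$ steps.
\end{corollary}

To our knowledge, this mixing bound was available for $q\ge(2+\delta)\Delta$ \cite{Jer}, for bounded
$\Delta$ \cite{CLV,BCC,Liu}, and for triangle-free graphs with $\Delta=\Omega(\log n)$ \cite{HV}. For
general graphs of unbounded degree with $q<2\Delta$, the previous bounds that we know of are at least
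quadratic in $n$ \cite{Vig,CDMPP}. The constant $11/6$ enters only through coupling independence. Any
proof of that property with a degree-free constant, for instance from the refined couplings of
\cite{CDMPP,CV}, can be used in its place.

All our results rest on a regularity estimate in the spirit of \cite{SY}. Curvature can be used in
nonlinear computations only for functions whose log-Lipschitz constant is below a threshold of order
$\kappa/(\kappa+R)$, and log-Sobolev extremizers need not be that regular. We show that \emph{ground
states of Lipschitz potentials} are. This proves the dual form of the LSI for regular potentials (Lemma
\ref{lm:core}). We then reduce general potentials to regular ones, by a Harnack inequality in Theorem
\ref{th:general}, and by revealing the spins in random order in Theorem \ref{th:spin}.

One natural question is left open. The second half of Theorem \ref{th:general} shows that the power
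$\kappa^{-2}$ cannot be improved for general chains, but we know of no Gibbs sampler that requires it.

\begin{conjecture}[Linear dependence for Gibbs samplers]
In the setting of Corollary \ref{co:gibbs}, we have $\tls\le C\log(2/\mu_\star)/\kappa$ with $C$
universal.
\end{conjecture}

Corollary \ref{co:gibbs} proves this when either $\kappa$ or $\mu_\star$ is bounded away from zero.

\section{Proofs}

\subsection{Regularity of ground states}

This subsection works in the generality needed for Theorem \ref{th:spin}. The metric $\dist$ is that of
any connected graph on $\dX$, the chain is $(\kappa,R)$-curved for it, and its jumps have length at
most $s$. The measure $\pi$ satisfies detailed balance but may vanish somewhere; its support is then
closed under the dynamics. Set
\[
\cH\phi(x):=\sum_yT(x,y)\big(e^{\phi(y)-\phi(x)}-1\big),\qquad \theta:=\frac{\kappa}{2s(\kappa+R)}.
\]
We start with a maximum principle for $\cH$. For $R=0$, estimates of this kind underlie \cite{M23,CMS}.

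\begin{lemma}[Nonlinear maximum principle]\label{lm:max}
If $x,y$ are neighbors and $\phi(y)-\phi(x)=\Lip(\phi)=\ell$, then
\[
\cH\phi(y)-\cH\phi(x)\le\ell\big(2R\sinh(s\ell)-\kappa e^{-s\ell}\big).
\]
The right-hand side is at most $-\kappa\ell/2$ when $\ell\le\theta/3$.
\end{lemma}

\begin{proof}
For a pair $(x',y')$, put $a=\phi(x')-\phi(x)$ and $a'=\phi(y')-\phi(y)$, so that
$a'-a\le\ell(\dist(x',y')-1)$. The sum $\sum c\,(a'-a)=\LL\phi(y)-\LL\phi(x)$ does not depend on the
coupling $c$, and is at most $-\kappa\ell$ by \eqref{ricci}. Now choose $c$ as in \eqref{sectional}.
Then $P:=\sum c\,(a'-a)_+\le R\ell$, and $\sum c\,(a'-a)_-\ge P+\kappa\ell$. Since $|a|,|a'|\le s\ell$
wherever $c>0$,
\[
\cH\phi(y)-\cH\phi(x)=\sum c\,(e^{a'}-e^{a})\le e^{s\ell}P-e^{-s\ell}(P+\kappa\ell).
\]
This is the first claim. For the second, use $2\sinh u\le3u$ and $e^{-u}\ge1-u$ with
$u=s\ell\le\kappa/(6(\kappa+R))$.
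\end{proof}

The next lemma is the key step. The supremum of its left-hand side over all $\psi$ is $\Ent(f)$.

\begin{lemma}[LSI for regular potentials]\label{lm:core}
For all $\psi\colon\dX\to\dR$ and all $f\ge0$ with $\EE[f]=1$,
\[
\EE[f\psi]-\log\EE[e^\psi]\le\frac8\kappa\max\Big\{1,\frac{\Lip(\psi)}\theta\Big\}\,\cE(\sqrt f).
\]
\end{lemma}

\begin{proof}
If $\lambda:=\Lip(\psi)/\theta>1$, the claim follows from the one for $\psi/\lambda$, because
$\lambda\log\EE[e^{\psi/\lambda}]\le\log\EE[e^\psi]$. So assume $\Lip(\psi)\le\theta$. Let $M=8/\kappa$
and
\[
\Lambda(\psi):=\max_{\EE[g^2]=1}\big\{\EE[g^2\psi]-M\cE(g)\big\},\qquad
J(\psi):=\Lambda(\psi)-\log\EE[e^\psi].
\]
We must show that $J(\psi)\le0$. This is clear for constant $\psi$, so let $\ell:=\Lip(\psi)/3>0$.

The function $\phi_t:=\log\big(e^{t(M\LL+\psi)}1\big)$ solves $\partial_t\phi_t=M\cH\phi_t+\psi$ with
$\phi_0=0$. We claim that $\Lip(\phi_t)<\ell$ for all $t$. Otherwise, at the first time when
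$\Lip(\phi_t)=\ell$, there are neighbors $x,y$ such that $\phi_t(y)-\phi_t(x)$ equals $\ell$ and has a
non-negative time derivative. By Lemma \ref{lm:max}, this derivative is at most
$-M\kappa\ell/2+3\ell=-\ell$, a contradiction.

The operator $M\LL+\psi$ is self-adjoint on $L^2(\pi)$, with top eigenvalue $\Lambda(\psi)$. Hence, on
the support of $\pi$, the function $e^{\phi_t-t\Lambda(\psi)}$ converges to the projection $g$ of $1$
onto the top eigenspace. This projection is non-zero, because the maximum defining $\Lambda(\psi)$ is
attained at a non-negative function. By the Lipschitz bound, $\phi_t-t\Lambda(\psi)$ converges on all
of $\dX$ along a subsequence, to some $\phi$ with $\Lip(\phi)\le\ell$. Set
$\psi':=2\phi-\log\EE[g^2]$. Then $\EE[e^{\psi'}]=1$, and $e^{\psi'/2}$ attains $\Lambda(\psi)$. By the
variational formula for entropy,
\[
J(\psi)=\EE[e^{\psi'}\psi]-\log\EE[e^\psi]-M\cE(e^{\psi'/2})
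\le\EE[e^{\psi'}\psi']-M\cE(e^{\psi'/2})\le J(\psi').
\]
Moreover $\Lip(\psi')\le\frac23\Lip(\psi)$. Iterating, we obtain potentials along which $J$ does not
decrease and the Lipschitz constant tends to zero. Since $J(\psi)\le\max\psi-\min\psi$ for every
potential, we conclude that $J(\psi)\le0$.
\end{proof}

Applied with $\psi=\log f$ to a non-constant extremizer, this lemma and the regularity theorem of
\cite{SY} already give the bound in Remark \ref{rk:SY}. A related threshold appears in Ollivier's
log-Sobolev inequality for a non-local gradient \cite{Oll}.

\subsection{Proof of Theorem \ref{th:general}}

Here $s=1$, so that $\kappa/\theta=2(\kappa+R)$. Wang \cite{Wang} showed how to pass from Harnack
inequalities to log-Sobolev inequalities on manifolds; see \cite{DLZ} for a recent log-Harnack
inequality for Markov chains. We need a Harnack inequality whose cost is \emph{linear} in the distance.

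\begin{lemma}[Harnack inequality]\label{lm:harnack}
Let $p:=3+\frac2\theta\log(1+\frac{4\kappa}b)$. For all $h>0$ and $x,y\in\dX$,
\[
\big(P_{1/\kappa}h(y)\big)^p\le e^{p\theta\,\dist(x,y)}\,P_{1/\kappa}(h^p)(x).
\]
\end{lemma}

\begin{proof}
Put $\phi_t=\log P_th$, $\chi_t=\frac1p\log P_t(h^p)$ and $\beta_t=\theta/(\kappa t)$. By Jensen's
inequality, $\phi_t\le\chi_t$. We show that
\[
\phi_t(y)-\chi_t(x)-\beta_t\,\dist(x,y)<0\qquad\text{for all }x\ne y\text{ and }0<t\le1/\kappa .
\]
This holds for small $t$. If it fails, consider the first time $t$ at which the expression vanishes for
some pair $x\ne y$. Its time derivative is then non-negative. Drop the index $t$, write
$\rho=\dist(x,y)$, and define
\[
w(z):=\min_{x'}\big\{\chi(x')+\beta\,\dist(x',z)\big\}.
\]
This function is $\beta$-Lipschitz, and satisfies $\phi\le w\le\chi$, $w(y)=\phi(y)$ and
$w(x)=\chi(x)$. Therefore
\[
\partial_t\phi(y)=\cH\phi(y)\le\cH w(y),\qquad
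\partial_t\chi(x)=\tfrac1p\cH(p\chi)(x)\ge\tfrac1p\cH(pw)(x).
\]
Moreover, $w$ increases by exactly $\beta$ at each step of any geodesic from $x$ to $y$. Summing Lemma
\ref{lm:max} along one of them gives $\cH w(y)-\cH w(x)<2R\beta^2e^\beta\rho$. Next, the function
$I(u):=\int_0^u(e^{pv}-e^v)\,dv$ is non-negative on $\dR$. Keeping only the jumps towards $y$, we get
\[
\tfrac1p\cH(pw)(x)-\cH w(x)=\sum_zT(x,z)\,I\big(w(z)-w(x)\big)\ge b\rho\,I(\beta).
\]
Finally, $-\partial_t\beta=2(\kappa+R)\beta^2$. The derivative under consideration is thus strictly
less than $\rho\big(\frac{2\kappa}\theta\beta^2e^\beta-bI(\beta)\big)$. Write $p=3+2m$. Since
$\beta\ge\theta$, convexity gives
\[
I(\beta)\ge\frac\beta2\big(e^{(1+m)\beta}-1\big)\ge\frac\beta2e^\beta\big(e^{m\beta}-1\big)
\ge\frac{\beta^2e^\beta}{2\theta}\big(e^{m\theta}-1\big)=\frac{2\kappa}{b\theta}\beta^2e^\beta .
\]
The derivative is therefore negative, a contradiction.
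\end{proof}

\begin{proof}[Proof of the upper bound]
Let $f>0$ with $\EE[f]=1$. Put $h=f^{1/p}$ and
\[
\psi(x):=p\max_y\big\{\log P_{1/\kappa}h(y)-\theta\,\dist(x,y)\big\}.
\]
Then $\Lip(\psi)\le p\theta$, and $e^\psi\le P_{1/\kappa}f$ by Lemma \ref{lm:harnack}. Hence
$\EE[e^\psi]\le1$, and Lemma \ref{lm:core} gives
$\EE[f\psi]\le\frac{8p}\kappa\cE(\sqrt f)$. On the other hand, any $u>0$ satisfies
\[
\big(u(y)-u(x)\big)\Big(\frac{f(y)}{u(y)}-\frac{f(x)}{u(x)}\Big)\le\big(\sqrt{f(y)}-\sqrt{f(x)}\big)^2
\]
by the AM-GM inequality. Thus
$\frac d{dt}\EE[f\log P_th]=-\cE(f/P_th,P_th)\ge-\cE(\sqrt f)$. As $\psi\ge p\log P_{1/\kappa}h$, we
obtain $\EE[f\psi]\ge\Ent(f)-\frac p\kappa\cE(\sqrt f)$. So $\tls\le9p/\kappa$, which is the claim.
\end{proof}

\begin{proof}[Proof of the lower bound]
We adapt M\"unch's idea \cite{M25} of placing a slow region before a fast one. On $\{0,\dots,3N\}$,
consider the birth-death chain with up and down rates
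\[
u_k=3bN+R(k-N)_+\quad(k<3N),\qquad v_k=3bN+R(k-N)_++\kappa k\quad(k>0),
\]
and $u_{3N}=v_0=0$. Its access rate is at least $b$. Couple two neighbors $k,k+1$ so that they jump in
the same direction as often as possible. The distance then has drift
$(u_{k+1}-v_{k+1})-(u_k-v_k)\le-\kappa$, and increases at rate
$(u_{k+1}-u_k)_++(v_k-v_{k+1})_+\le R$. So the chain is $(\kappa,R)$-curved.

Let $f=\nu/\pi$, where $\nu$ is the probability measure on $\{2N,\dots,3N\}$ whose square root is a
multiple of one arch of a sine, vanishing at both ends. The ratio $\pi(k)/\pi(k-1)=u_{k-1}/v_k$ is
always at most $1$, and is at most $(1+\frac\kappa{6b})^{-1}$ for $N/2\le k\le N$. Therefore
\[
\Ent(f)\ge\log\frac1{\pi(\{2N,\dots,3N\})}\ge\frac N2\log\Big(1+\frac\kappa{6b}\Big)-\log(N+1).
\]
For $2N\le k<3N$, we have $u_k\ge RN$ and $0\le v_{k+1}-u_k\le R+3\kappa N$. Also $v_{k+1}=O(N)$, and
the increments of $\sqrt\nu$ are $O(N^{-3/2})$. Hence
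\[
\cE(\sqrt f)=\sum_k\Big(\sqrt{\nu(k)u_k}-\sqrt{\nu(k+1)v_{k+1}}\Big)^2
\le\frac{(R+3\kappa N)^2}{2RN}+O(1/N).
\]
Taking $N$ large completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:spin}}

Fix $f>0$ with $\EE[f]=1$, and let $\nu=f\mu$. Write $\mu^{(j)},\nu^{(j)}$ for the marginals at site
$j$. With the convention $0/0=0$, set
\[
\cD(\nu,\mu):=\sum_{j}\sum_{a\in Q}
\frac{\big(\nu^{(j)}(a)-\mu^{(j)}(a)\big)^2}{\nu^{(j)}(a)+\mu^{(j)}(a)}.
\]
This quantity is detected by additive potentials. For $\gamma>0$, let
\begin{equation}\label{test}
\psi_j:=\frac1{2\gamma}\,\frac{\nu^{(j)}-\mu^{(j)}}{\nu^{(j)}+\mu^{(j)}},\qquad
\psi(x):=\sum_j\psi_j(x_j),\qquad\Psi(x):=\sum_j\psi_j(x_j)^2 .
\end{equation}
Then $|\psi_j|\le1/(2\gamma)$, and a direct computation gives
\begin{equation}\label{dual}
\nu(\psi)-\mu(\psi)-\gamma\big(\nu(\Psi)+\mu(\Psi)\big)=\frac{\cD(\nu,\mu)}{4\gamma}.
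\end{equation}
Taking $\gamma$ large makes these potentials regular, however irregular $f$ may be.

\begin{lemma}[Marginals and Dirichlet form]\label{lm:marginals}
If $\LL$ is $s$-local, reversible with respect to $\mu$, and $(\kappa,R)$-curved on $\Omega$ with
$\kappa\le1$, then
\[
\cD(\nu,\mu)\le\frac{576\,s(1+R)}{\kappa^2}\,\cE(\sqrt f).
\]
\end{lemma}

\begin{proof}
Take $\gamma=18s(1+R)/\kappa$. For $0<t\le1$, put $\chi_j=t\psi_j-\gamma t^2\psi_j^2$ and
$\chi=\sum_j\chi_j(x_j)=t\psi-\gamma t^2\Psi$. Each $\chi_j$ has oscillation at most $1/\gamma$, so
$\Lip(\chi)\le\theta$, and $\chi$ changes by at most $s/\gamma\le1/18$ along a jump $x\to y$. For such
a jump,
\begin{align*}
\big(e^{\chi(y)/2}-e^{\chi(x)/2}\big)^2
&\le\tfrac12\min\big(e^{\chi(x)},e^{\chi(y)}\big)\big(\chi(y)-\chi(x)\big)^2\\
&\le s\sum_{j:\,x_j\ne y_j}\big(e^{\chi(x)}\chi_j(x_j)^2+e^{\chi(y)}\chi_j(y_j)^2\big).
\end{align*}
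We sum over jumps, using reversibility, the bound on the rates, and $|\chi_j|\le\frac32t|\psi_j|$. This
gives $\cE(e^{\chi/2})\le\frac94st^2\,\EE[e^\chi\Psi]$. Lemma \ref{lm:core}, applied to the potential
$\chi$ and the density $f_t=e^\chi/\EE[e^\chi]$, now yields
\[
\Ent(f_t)\le\frac8\kappa\,\cE(\sqrt{f_t})\le\gamma t^2\,\EE[f_t\Psi].
\]
We conclude by Herbst's argument. The function $L(t):=\log\EE[e^{t\psi-\gamma t^2\Psi}]$ satisfies
$tL'(t)-L(t)=\Ent(f_t)-\gamma t^2\EE[f_t\Psi]\le0$. So $L(t)/t$ is non-increasing, and
$L(1)\le L'(0)=\mu(\psi)$. Applying Lemma \ref{lm:core} again, with the density $f$ and $t=1$, we get
\[
\nu(\psi)-\gamma\nu(\Psi)-\mu(\psi)\le\frac8\kappa\,\cE(\sqrt f).
\]
By \eqref{dual}, the left-hand side is at least $\cD(\nu,\mu)/(4\gamma)$.
\end{proof}

To recover the full entropy, we reveal the spins in random order. This form of the martingale method
\cite{LY} is the one used in \cite{CLV,CE}. With $\KL$ denoting relative entropy, set
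\[
F(S):=\EE[\Ent_Sf]=\sum_x\nu(x)\,\KL(\nu_S^x\,|\,\mu_S^x),\qquad
\partial F(S):=\sum_{j\in S}\big(F(S)-F(S\setminus j)\big).
\]
By the chain rule, $F$ is non-decreasing, and $F(S)-F(S\setminus j)$ is the $\nu$-average of the
relative entropy between the $j$-th marginals of $\nu_S^x$ and $\mu_S^x$. Let $S_p$ contain each site
independently with probability $p$, and let $\dE$ denote expectation over $S_p$. Russo's formula reads
\begin{equation}\label{russo}
\frac d{dp}\,\dE[F(S_p)]=\frac1p\,\dE[\partial F(S_p)].
\end{equation}

\begin{lemma}[Revealing one spin]\label{lm:reveal}
Under \eqref{stability}, every $S\subseteq V$ satisfies
\[
\partial F(S)\le\sum_{j\in S}F(j)+4\log(eB)\sum_x\nu(x)\,\cD(\nu_S^x,\mu_S^x).
\]
\end{lemma}

\begin{proof}
By conditioning on the spins outside $S$, we may assume that $S=V$. Fix $j$, and let
$m=\sum_x\nu(x)\mu_j(\cdot|x)$. Then $m\le B\mu^{(j)}$ by \eqref{stability}, and
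$F(j)\ge\KL(\nu^{(j)}|m)$ by convexity. Relative entropy is a sum over $a\in Q$ of terms
$k(u,v):=u\log(u/v)-u+v\ge0$. So it suffices to check that
\[
k(u,v)\le k(u,w)+4\log(eB)\frac{(u-v)^2}{u+v}\qquad\text{whenever }w\le Bv .
\]
If $u\le3v$, then $k(u,v)\le(u-v)^2/v\le4(u-v)^2/(u+v)$. If $u\ge3v$, then
$k(u,v)\le u\log(u/v)\le k(u,w)+u\log(eB)$, and $u\le3(u-v)^2/(u+v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:spin}]
The generator $\LL_S$ is reversible with respect to each $\mu_S^x$. Let $\cE_S$ be its Dirichlet form
under $\mu$. Applying Lemma \ref{lm:marginals} on each face and averaging, we get
\[
\sum_x\nu(x)\,\cD(\nu_S^x,\mu_S^x)\le\frac{576\,s(1+R)}{\kappa^2}\,\cE_S(\sqrt f).
\]
A given jump is retained in $\LL_{S_p}$ with probability at most $p$, so $\dE[\cE_{S_p}]\le p\,\cE$. By
Lemma \ref{lm:reveal}, the right-hand side of \eqref{russo} is therefore at most
\[
\sum_{j\in V}F(j)+\frac{2304\,s(1+R)\log(eB)}{\kappa^2}\,\cE(\sqrt f).
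\]
Integrate over $p\in[0,1]$, noting that $F(\emptyset)=0$ and $F(V)=\Ent(f)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:gibbs}]
Consider any dynamics in which spin $j$ is resampled at rate one from a law $r_j(\cdot|x)$. Let $x,y$
differ only at $i$, and let $\tau_j=\|r_j(\cdot|x)-r_j(\cdot|y)\|_\tv$. If each update is coupled
optimally, the distance drops to $0$ at rate $1-\tau_i$, and rises to $2$ at rate
$\sum_{j\ne i}\tau_j$. Consequently,
\begin{equation}\label{natural}
\text{if }\textstyle\sum_j\tau_j\le1-\kappa\text{ for all neighbors, then every }\LL_S\text{ is }
(\kappa,1-\kappa)\text{-curved}.
\end{equation}
For the Gibbs sampler, the classical inequality $\Var(\sqrt f)\le\Ent(f)$ gives
$\cE(\sqrt f)=\sum_j\EE[\Var_j\sqrt f]\le\sum_j\EE[\Ent_jf]$. The first claim thus follows from Theorem
\ref{th:spin}. The second follows from Theorem \ref{th:general}, with $\kappa+R=1$ and $b\ge\mu_\star$.

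We finally check that the curvature is not larger than \eqref{dobrushin} indicates. Let
$A_j=\{a:\mu_j(a|y)>\mu_j(a|x)\}$ and $\phi(z)={\bf 1}_{z_i=y_i}+\sum_{j\ne i}{\bf 1}_{z_j\in A_j}$.
Then $\phi(y)-\phi(x)=\Lip(\phi)=1$ and $\LL\phi(y)-\LL\phi(x)=-1+\sum_j\tau_j$, so no coupling has a
smaller drift.
\end{proof}

\subsection{Proof of Theorem \ref{th:CI}}

We keep the notation $f,\nu,F$. In this subsection, $C$ denotes constants that depend only on $A,B,K$,
and
\[
\eta:=32K^2B\log(eB),\qquad\varepsilon:=\frac1{2AK}.
\]
As in \cite{CLV,CF}, we first pin most of the spins. The remaining system satisfies path coupling,
except near a few vertices that keep too many free neighbors. We will integrate those regions out, and
apply Theorem \ref{th:spin} to the resulting marginal.

Our first lemma bounds the entropy lost by pinning. It is a multi-spin version of the principle that
spectral independence and marginal stability imply entropic independence \cite{CFYZ,CE}.

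\begin{lemma}[Entropic independence]\label{lm:EI}
Every $S\subseteq V$ satisfies $\partial F(S)\le\eta F(S)+\sum_{j\in S}F(j)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:reveal}, it suffices to show that $\cD(\nu,\mu)\le8K^2B\,\KL(\nu|\mu)$ on each face.
We write the proof for $S=V$, the other faces being identical. Use \eqref{test} with $\gamma=2K^2B$,
and put $v_j=\mu^{(j)}(\psi_j^2)$. Reveal the spins of $X\sim\mu$ in uniformly random order. At a given
stage, let $S'$ be the set of unrevealed sites, and $\mu'$ the conditional law of $X$. For $i\in S'$,
let $\xi_i(a)=\mu'(\psi|X_i=a)-\mu'(\psi)$.

The map $(\psi_j)_{j\in S'}\mapsto(\xi_i)_{i\in S'}$ is linear. It acts on the direct sum of the $L^2$
spaces of the marginals of $\mu'$, modulo constants. It is self-adjoint there, because its bilinear
form is the covariance of additive functions. By \eqref{CI}, it has norm at most $K$ for the norm given
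by the largest oscillation of a component. Its eigenvalues are therefore at most $K$ in modulus. Thus
$|\xi_i|\le K/\gamma\le1$, and
\[
\sum_{i\in S'}\mu'(\xi_i^2)\le K^2\sum_{j\in S'}\mu'(\psi_j^2)\le K^2B\sum_{j\in S'}v_j
=\frac\gamma2\sum_{j\in S'}v_j ,
\]
where we used that the marginals of $\mu'$ are at most $B$ times those of $\mu$. Since $\xi_i$ is
centered and $\gamma v_i\le1$, it follows that
\[
\frac1{|S'|}\sum_{i\in S'}e^{-\gamma v_i}\mu'(e^{\xi_i})
\le\frac1{|S'|}\sum_{i\in S'}\Big(1-\frac{\gamma v_i}2+\mu'(\xi_i^2)\Big)\le1 .
\]
In other words, $\exp\big(\mu'(\psi)+\gamma\sum_{j\in S'}v_j\big)$ is a supermartingale. Comparing its
final and initial values gives $\log\mu(e^\psi)\le\mu(\psi)+\gamma\mu(\Psi)$. By \eqref{dual}, we
conclude that $\KL(\nu|\mu)\ge\nu(\psi)-\log\mu(e^\psi)\ge\cD(\nu,\mu)/(4\gamma)$.
\end{proof}

Given $S\subseteq V$, call a vertex of $S$ \emph{heavy} if it has more than $\varepsilon\Delta$
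neighbors in $S$. Let $H$ consist of the heavy vertices and their neighbors in $S$, and let
$U=S\setminus H$. For $j\in U$, let $H_j$ be the union of $\{j\}$ and of the connected components of
$H$ adjacent to $j$.

\begin{lemma}[Integrating out the heavy vertices]\label{lm:heavy}
With $H'$ ranging over the components of $H$,
\[
F(S)\le\sum_{H'}F(H')+C\sum_{j\in U}F(H_j).
\]
\end{lemma}

\begin{proof}
Fix the spins outside $S$ according to some $x^0\in\mathrm{supp}\,\mu$, and let $\bar\mu$ be the
marginal of $\mu_S^{x^0}$ on $Q^U$. Its stability constant is at most $B$, because its single-site
conditional laws are averages of those of $\mu$. Consider the dynamics on $Q^U$ that resamples each
spin $j$ at rate one from
\[
r_j(\cdot|x):=\sum_z\mu_H^x(z)\,\mu_j(\cdot|z),
\]
where $x$ is extended by $x^0$ outside $U$. The flow $\bar\mu(x)r_j(a|x)$ is the sum of
$\mu_S^{x^0}(z)\mu_j(a|z)$ over all $z$ that agree with $x$ on $U$. So this dynamics is reversible with
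respect to $\bar\mu$, and its Dirichlet form is that of the Gibbs sampler of $\mu_S^{x^0}$, restricted
to functions of the spins in $U$.

Let $x,y\in Q^U$ differ at one site. By \eqref{CI}, we can couple $Z\sim\mu_H^x$ and $Z'\sim\mu_H^y$ so
that they differ at no more than $K$ sites on average. These sites lie in $S$. A vertex of $S$ that has
a neighbor in $U$ is not heavy, so it has at most $\varepsilon\Delta$ neighbors in $U$. Since
$\mu_j(\cdot|z)$ depends only on the neighbors of $j$, the first half of \eqref{CI} gives
\[
\sum_{j\in U}\|r_j(\cdot|x)-r_j(\cdot|y)\|_\tv\le\frac A\Delta\cdot K\cdot\varepsilon\Delta=\frac12 .
\]
By \eqref{natural}, Theorem \ref{th:spin} applies to $\bar\mu$ with $s=1$ and $\kappa=R=1/2$. We apply
it to $\bar f(x):=\mu_H^x(f)$, and average over $x^0\sim\mu$. The single-site entropies of $\bar f$
under $\bar\mu$ are the functions $\Ent_{H\cup j}\bar f$, so
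\[
\EE[\Ent_S\bar f]\le\sum_{j\in U}\EE[\Ent_{H\cup j}\bar f]+C\sum_{j\in U}\EE\Big[\Var_j\sqrt{\bar f}\Big].
\]
Now $\EE[\Var_j\sqrt{\bar f}]\le\EE[\Ent_j\bar f]\le\EE[\Ent_{H\cup j}\bar f]$. Also
$\EE[\Ent_{S'}\bar f]=F(S')-F(H)$ for every $S'\supseteq H$, by the chain rule. Therefore
\[
F(S)-F(H)\le C\sum_{j\in U}\big(F(H\cup j)-F(H)\big).
\]
Finally, disjoint non-adjacent sets are conditionally independent, so $F$ is subadditive over such
sets. This gives $F(H)\le\sum_{H'}F(H')$, and
$F(H\cup j)\le F(H_j)+F(H\setminus H_j)\le F(H_j)+F(H)$.
\end{proof}

A crude estimate is enough for the sets that appear on the right-hand side.

\begin{lemma}[Polynomial bound]\label{lm:poly}
If $\varepsilon\Delta\ge2\eta$, then $F(S)\le C|S|^{2\eta}\sum_{j\in S}F(j)$ for every $S\subseteq V$.
\end{lemma}

\begin{proof}
Let $\Sigma=\sum_{j\in S}F(j)$ and $\tilde F=F+\Sigma$. By Lemma \ref{lm:EI}, we have
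$\partial\tilde F(S')\le\eta\tilde F(S')$ for all $S'\subseteq S$. If $|S'|=m>2\eta$, some $j\in S'$
therefore satisfies
\[
\tilde F(S'\setminus j)\ge(1-\eta/m)\tilde F(S')\ge e^{-2\eta/m}\tilde F(S').
\]
Removing such sites one at a time, we reach a set $S'$ with $|S'|\le2\eta$ and
$\tilde F(S)\le|S|^{2\eta}\tilde F(S')$. This set has no heavy vertex, so $F(S')\le C\Sigma$ by Lemma
\ref{lm:heavy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:CI}]
Let $\Sigma=\sum_{j\in V}F(j)$. By \eqref{russo} and Lemma \ref{lm:EI}, the function
$p\mapsto p^{-\eta}\big(\dE[F(S_p)]+\Sigma\big)$ is non-increasing. Taking $p=\varepsilon/8$, we get
\begin{equation}\label{dilution}
\Ent(f)=F(V)\le p^{-\eta}\big(\dE[F(S_p)]+\Sigma\big).
\end{equation}
Let $S=S_p$. Let $W\subseteq V$ be the set of vertices within distance $2$ of a heavy vertex. Let $N_i$
be the size of the component of $i$ in $W$, with $N_i=0$ if $i\notin W$. Every component of $H$, and
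every $H_j\ne\{j\}$, is a connected subset of $W$. In particular, $i$ belongs to at most $N_i+1$ of the
sets $H_j$. Lemmas \ref{lm:heavy} and \ref{lm:poly} thus give
\begin{equation}\label{weights}
F(S)\le C\sum_{i\in V}(1+N_i)^{2\eta+1}F(i).
\end{equation}

We bound the moments of $N_i$ by the counting argument familiar from the algorithmic local lemma
\cite{Beck}. A given vertex is heavy with probability at most
$(ep/\varepsilon)^{\varepsilon\Delta}\le2^{-\varepsilon\Delta}$. These events are independent for
vertices at mutual distances at least $3$. If $i\in W$, choose a maximal set $I$ of heavy vertices in
its component that are at mutual distances at least $3$. Every vertex of the component is within
distance $4$ of $I$. Hence $N_i\le|I|\Delta^5$, and $I\cup\{i\}$ is connected by steps of length at most
$9$. If $|I|=m$, then $I\cup\{i\}$ is the range of a sequence of $2m$ such steps from $i$, which leaves
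at most $2\Delta^{20m}$ possibilities for $I$. Consequently,
\[
\dE\big[(1+N_i)^{2\eta+1}\big]
\le1+\sum_{m\ge1}(1+m\Delta^5)^{2\eta+1}\cdot2\Delta^{20m}\,2^{-\varepsilon\Delta m}\le2
\]
once $\Delta\ge\Delta_0(A,B,K)$. With \eqref{dilution} and \eqref{weights}, this gives
$\Ent(f)\le C\Sigma$.
\end{proof}

\subsection{Proof of Corollary \ref{co:colorings}}

Put $m=q-\Delta$. In both cases, $m\ge3\Delta/4$ and $m\ge2$. The law $\mu_j(\cdot|x)$ is uniform on at
least $m$ colors. Recoloring one neighbor adds at most one color and removes at most one, so it changes
this law by at most $1/m$ in total variation. We may thus take $A=4/3$.

Next, suppose that $\mu_j(a|x)>0$, so that no neighbor of $j$ outside $S$ has color $a$. Revealing the
other neighbors one by one shows that, under $\mu_S^x$, none of them has color $a$ with probability at
least $(1-1/m)^\Delta\ge4^{-4/3}$. Hence $\mu_S^x(X_j=a)\ge4^{-4/3}/q$, and $B\le4^{4/3}q/m\le15$.

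If $q\ge3\Delta$, then \eqref{dobrushin} holds with $\kappa=1/2$, and the result follows from Corollary
\ref{co:gibbs} and path coupling. Otherwise $q\le3n$, so the mixing bound follows from the bound on
$\tat$. The latter is known when $\Delta$ and $q$ are bounded \cite{CLV,BCC,Liu}. By Theorem
\ref{th:CI}, it only remains to verify that $W_1(\mu_S^x,\mu_S^y)\le K(\delta)$.

For triangle-free graphs with $q\ge(\alpha_\star+\delta)\Delta$, this is proved in \cite{CF}, by the
recursive coupling of \cite{FGYZ}. Improper boundary conditions cause no difficulty, since edges with no
endpoint in $S$ can be deleted. For general graphs, we deduce it from Vigoda's coupling, by the argument
of \cite{BCC,Liu}. We give the details to show that the constant does not depend on $\Delta$.

Given a configuration, not necessarily proper, and a pair of colors, consider the graph formed by the
vertices with these colors and the edges that join one color to the other. Its components are called
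\emph{clusters}. The \emph{flip dynamics} exchanges the two colors on each cluster of size $k$ at rate
$p_k/q$. Vigoda \cite{Vig} proved the following, for suitable $p_1,\dots,p_6\in[0,1]$ and $p_k=0$ for
$k\ge7$. On any graph, two configurations that differ only at a vertex $v$ admit a coupling under which
the Hamming distance has drift at most $-1+11\deg(v)/(6q)$.

Let $\LL^x$ be the dynamics on $Q^S$ that freezes the spins outside $S$ according to $x$, and flips only
the clusters contained in $S$. It is reversible with respect to $\mu_S^x$. Attach to each $u\notin S$
six new leaves of each color other than $x_u$. In the enlarged graph, no cluster containing a vertex of
$V\setminus S$ can flip, so the jump rates of the spins in $S$ are those of $\LL^x$. The degrees in $S$
are unchanged. Projecting Vigoda's coupling onto $S$ therefore shows that $\LL^x$ satisfies
\eqref{ricci} with $\kappa=1-11\Delta/(6q)\ge\delta\Delta/q$.

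Now let $x,y$ differ only at $i$. We may assume that $i\notin S$, since otherwise $\mu_S^x=\mu_S^y$. At
$z\in Q^S$, the generators $\LL^x$ and $\LL^y$ differ only through clusters that contain a neighbor $u$
of $i$ and use the colors $\{z_u,x_i\}$ or $\{z_u,y_i\}$. There are at most $2\Delta$ such flips, each
of rate at most $1/q$ and size at most $6$. For any $1$-Lipschitz function $\phi$ on $Q^S$, we obtain
\[
\mu_S^y(\phi)-\mu_S^x(\phi)=\int_0^\infty\mu_S^y\big((\LL^y-\LL^x)e^{t\LL^x}\phi\big)\,dt
\le\frac{12\Delta}q\int_0^\infty e^{-\kappa t}\,dt\le\frac{12}\delta .
\]
By Kantorovich duality, and counting the disagreement at $i$, we may take $K=1+12/\delta$. \qed

\end{document}
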